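# The cosmetic crossing conjecture for alternating links and positive knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cosmetic crossing conjecture for every link whose branched double cover is an L-space, and hence for all alternating and quasi-alternating knots. This removes the definiteness hypothesis from Boninger's theorem. We also prove the conjecture for all positive knots. Both results allow any nonzero number of full twists. They follow from an obstruction valid for every knot: in each cyclic branched cover, the lifts of a cosmetic crossing circle die in every nilpotent quotient of the fundamental group.

## 1. Introduction

Manifolds are smooth and oriented, and $Y\cong Y'$ means orientation-preserving diffeomorphism. Two oriented links are *equivalent* if they are isotopic, possibly after reversing all components. We write $\Sigma_m(L)$ for the $m$-fold cyclic branched cover of $L\subset S^3$, and $\Delta_L$ for the one-variable Alexander polynomial. Its degree means its breadth. An *L-space* is a rational homology sphere $Y$ with $\dim\widehat{HF}(Y;\mathbb F_2)=|H_1(Y)|$.

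A *crossing circle* $c$ is the boundary of a disk $D$ that meets $L$ transversely in two points of opposite sign. Let $L_n$ be the link obtained by $-1/n$ surgery on $c$, that is, by inserting $n$ full twists at $D$. Call $c$ *cosmetic* if $L_n$ is equivalent to $L$ for some $n\ne0$. Call it *nugatory* if it bounds an embedded disk in $S^3\setminus L$.

The generalized cosmetic crossing conjecture says that every cosmetic crossing circle is nugatory. Lin's original conjecture is the case of knots with $n=\pm1$.

### Previous results

The conjecture was known for the following classes:

- the unknot (Scharlemann–Thompson [ST]);
- two-bridge knots (Torisu [T]);
- fibered knots (Kalfagianni [K]);
- genus one knots with $\Delta\neq1$ (Ito [I1], after Balm–Friedl–Kalfagianni–Powell [BFKP]);
- certain satellites (Balm–Kalfagianni [BK]).

Wang [W] proved it for crossings whose oriented resolution is a split link.

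When $\Sigma_2(L)$ is an L-space, the results I know all require a further hypothesis.

- Lidman and Moore [LM] treat knots for which $H_1(\Sigma_2)$ is a sum of cyclic groups of square-free order. Ito [I2] added further cases.
- Boninger [B1], the paper improved here, treats links that bound a definite Seifert surface.
- Boninger [B2] later treated knots whose Alexander polynomial has no nontrivial factor $f(t)f(t^{-1})$.

This account is from memory. I know of no earlier proof for all alternating knots or for all positive knots.

### New results

**Theorem A.** *Let $L$ be an oriented link such that $\Sigma_2(L)$ is an L-space. Then every cosmetic crossing circle of $L$ is nugatory.*

By [OS], this applies to **all non-split alternating links and all quasi-alternating links**.

**Theorem B.** *Let $K$ be a knot with $\deg\Delta_K=2g(K)$. Suppose that the exterior of every minimal genus Seifert surface is a handlebody, or that $g(K)=1$. Then every cosmetic crossing circle of $K$ is nugatory.*

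*In particular, this holds for **all positive knots**, and for all small knots and Montesinos knots with $\deg\Delta_K=2g(K)$.*

Theorem B has no L-space hypothesis. It also recovers the fibered and genus one theorems above. Both theorems come from the following general obstruction.

**Theorem C.** *Let $L$ be an oriented link with $\Delta_L\ne0$, for example any knot. Let $c\subset S^3\setminus L$ be unknotted in $S^3$, with total linking number $\operatorname{lk}(c,L)=0$. Suppose that $-1/n$ surgery on $c$, for some $n\neq 0$, gives a link $L_n$ equivalent to $L$.*

1. *For every $m$, every lift of $c$ lies in every term of the lower central series of $\pi_1\Sigma_m(L)$. In particular, it is null-homologous.*
2. *Let $G=\pi_1(S^3\setminus L)$, and let $G_0$ be the kernel of the total linking number $G\to\mathbb Z$. Then $c$ is killed by every homomorphism $\varphi$ from $G$ to a finite group for which $\varphi(G_0)$ is nilpotent.*

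I do not prove the full conjecture. For instance, Theorem C gives no information for knots with $\Delta=1$.

### Method and credit

A cosmetic twist gives negative semidefinite cobordisms from various covers to themselves. We match spin$^c$ structures on the two ends so that correction terms cannot decrease. The sums of the correction terms at the two ends agree, and this forces the attaching circles to be homologically trivial.

The use of correction terms against cosmetic surgeries is familiar from work such as that of Ni and Wu [NW]. The passage from a null-homologous lift to a nugatory crossing in §5 is the strategy of Lidman and Moore. The use of minimal genus surfaces in §6 follows Scharlemann and Thompson. Studying nilpotent quotients of the commutator subgroup through Seifert surfaces goes back to Mayland and Murasugi [MM].

## 2. Definite traces

Let $Y$ be a closed connected 3-manifold. A *trace* is a cobordism $W$ from $Y$ to $Y'$ obtained by attaching 2-handles to $Y\times[0,1]$ along an oriented framed link $J_1\cup\dots\cup J_r$. Call it *definite* if $\sigma(W)=-r$.

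The cores of the handles identify $H_2(W,Y)$ with $\mathbb Z^r$. Consider the exact sequence
$$H_2(Y;\mathbb Q)\to H_2(W;\mathbb Q)\to\mathbb Q^r\to H_1(Y;\mathbb Q)\to H_1(W;\mathbb Q)\to0 .$$
The image of the first map lies in the radical of the intersection form. So a definite trace has the following properties.

- Every $J_i$ is rationally null-homologous, and $H_1(Y;\mathbb Q)\to H_1(W;\mathbb Q)$ is an isomorphism.
- The radical is exactly the image of $H_2(Y;\mathbb Q)$.
- The induced form on $\mathbb Q^r$ is negative definite. Its matrix $\Lambda$ is the rational linking matrix of the framed link.

Since $W$ is also built from $Y'$ with $r$ two-handles, the radical is also the image of $H_2(Y';\mathbb Q)$, and $b_1(Y')=b_1(W)=b_1(Y)$.

For the rest of this section $W$ is definite. Let $H(W)\subset H^2(W;\mathbb Z)$ be the group of classes that vanish on the radical. These are the classes whose restriction to $Y$, or equivalently to $Y'$, is torsion. Evaluation on the basis of $H_2(W;\mathbb Q)/\text{radical}=\mathbb Q^r$ gives a homomorphism
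$$v:H(W)\to\mathbb Q^r .$$
It takes $H^2(W,Y)$ isomorphically onto $\mathbb Z^r$. By duality, it takes $H^2(W,Y')\cong H_2(W,Y)$ isomorphically onto $\Lambda\mathbb Z^r$.

Let $\mathcal S(Y)$ be the finite nonempty set of spin$^c$ structures on $Y$ with torsion first Chern class. Let $\mathcal S(W)$ be the set of spin$^c$ structures on $W$ with $c_1\in H(W)$. For $\mathfrak s\in\mathcal S(W)$ put
$$\kappa(\mathfrak s)=\tfrac12v(c_1(\mathfrak s)),\qquad 
\delta(\mathfrak s)=\frac{c_1(\mathfrak s)^2+r}{4}=\frac r4+\kappa(\mathfrak s)^T\Lambda^{-1}\kappa(\mathfrak s).$$
Then $\kappa(\mathfrak s+x)=\kappa(\mathfrak s)+v(x)$ for $x\in H(W)$. Since $H^3(W,Y)=H^3(W,Y')=0$, we obtain two facts.

**(R)** Restriction $\mathcal S(W)\to\mathcal S(Y)$ is onto, and $\kappa$ maps each fibre bijectively onto a coset of $\mathbb Z^r$.

**(R′)** Restriction $\mathcal S(W)\to\mathcal S(Y')$ is onto, and $\kappa$ maps each fibre bijectively onto a coset of $\Lambda\mathbb Z^r$.

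We use the fully twisted correction term $\underline d(Y,\mathfrak t)\in\mathbb Q$. It is defined for every closed connected $Y$ and every $\mathfrak t\in\mathcal S(Y)$, and it is invariant under orientation-preserving diffeomorphisms.

**Theorem (Behrens–Golla [BG, §4]).** *Let $(W,\mathfrak s)$ be a negative semidefinite spin$^c$ cobordism from $(Y,\mathfrak t)$ to $(Y',\mathfrak t')$, with $\mathfrak t,\mathfrak t'$ torsion. If $H_1(Y;\mathbb Q)\to H_1(W;\mathbb Q)$ is injective, then*
$$c_1(\mathfrak s)^2+b_2^-(W)\le4\underline d(Y',\mathfrak t')-4\underline d(Y,\mathfrak t)+2b_1(Y')-2b_1(Y).$$

**Lemma 2.1.** *Let $W$ be a definite trace and $f:Y\to Y'$ an orientation-preserving diffeomorphism. Suppose $\mathcal E\subset\mathcal S(W)$ restricts bijectively onto a set $\mathcal T\subset\mathcal S(Y)$, and also bijectively onto $f_*\mathcal T\subset\mathcal S(Y')$. Then $\sum_{\mathfrak s\in\mathcal E}\delta(\mathfrak s)\le0$.*

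*Proof.* The theorem gives $\delta(\mathfrak s)\le\underline d(Y',\mathfrak s|_{Y'})-\underline d(Y,\mathfrak s|_Y)$. The right-hand sides sum to zero over $\mathcal E$. ∎

A *common transversal* for $W$ is a subset of $\mathbb Q^r$ that meets each coset of $\mathbb Z^r$ exactly once and each coset of $\Lambda\mathbb Z^r$ exactly once.

**Lemma 2.2.** *A definite trace with $Y\cong Y'$ has a bounded common transversal.*

*Proof.* Put $U=v(H(W))$. Restriction $H(W)\to\operatorname{Tors}H^2(Y)$ is onto, and $v$ maps its kernel isomorphically onto $\mathbb Z^r$. Hence
$$|\operatorname{Tors}H^2(Y)|=|\ker v|\,[U:\mathbb Z^r].$$
The same formula holds for $Y'$ and $\Lambda\mathbb Z^r$. So the two lattices have the same finite index in $U$.

Within a coset of $\mathbb Z^r+\Lambda\mathbb Z^r$ there are therefore equally many cosets of each lattice, and every coset of one meets every coset of the other. Pair them off and choose a point in each paired intersection. This gives a finite set of common coset representatives in $U$. Its sum with a set of representatives for $\mathbb Q^r/U$, chosen in $[0,1)^r$, is the required set. ∎

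## 3. Nilpotent quotients

Fix an integer $N\ge2$. For a group $\Gamma$, define
$$P_1\Gamma=\Gamma,\qquad P_{k+1}\Gamma=[\Gamma,P_k\Gamma]\,(P_k\Gamma)^N .$$
These subgroups are characteristic, and a surjection of groups maps $P_k$ onto $P_k$. They have finite index when $\Gamma$ is finitely generated. If $\Gamma$ is nilpotent of order $N$, then $P_k\Gamma=1$ for large $k$.

**Proposition 3.1.** *Let $W$ be a definite trace with $\Lambda=-I$ and $Y\cong Y'$. Then every $J_i$ lies in every term of the lower central series of $\pi_1Y$.*

*Proof.* Write $\pi=\pi_1Y$, $\pi'=\pi_1Y'$ and $\Gamma=\pi_1W$. Fix an orientation-preserving diffeomorphism $f:Y\to Y'$.

Finitely generated nilpotent groups are residually finite. So it suffices to show that all $J_i$ lie in $P_k\pi$, for every $N$ and $k$. We fix $N$ and induct on $k$, the case $k=1$ being trivial. Assume that all $J_i$ lie in $P_k\pi$.

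**Step 1: a cover of $W$.** Both $\pi$ and $\pi'$ surject onto $\Gamma$, and the kernel of $\pi\to\Gamma$ is normally generated by the $J_i$. Thus $\pi/P_k\pi\to\Pi:=\Gamma/P_k\Gamma$ is an isomorphism. Since $\pi'\cong\pi$, the map $\pi'/P_k\pi'\to\Pi$ is a surjection between finite groups of the same order. So it is an isomorphism too.

Let $\widetilde W\to W$ be the regular cover with deck group $\Pi$. Its ends $\widetilde Y$ and $\widetilde Y'$ are the connected covers corresponding to $P_k\pi$ and $P_k\pi'$. Hence $f$ lifts to a diffeomorphism $\tilde f:\widetilde Y\to\widetilde Y'$, which conjugates the deck group onto the deck group. The cobordism $\widetilde W$ is a trace with $\tilde r=|\Pi|r$ handles, attached along the lifts of the $J_i$.

Gluing the ends by $\tilde f$ and $f$ produces a $|\Pi|$-sheeted covering of closed 4-manifolds. Novikov additivity and multiplicativity of the signature give
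$$\sigma(\widetilde W)=|\Pi|\,\sigma(W)=-\tilde r.$$
So $\widetilde W$ is definite.

The group $\Pi$ permutes the coordinates of $\mathbb Q^{\tilde r}$. The map $\kappa$ and the linking matrix $\widetilde\Lambda$ are equivariant. The linking number of a lifted framing curve with the full preimage of $J_j$ equals the corresponding linking number in $Y$, as one sees by lifting a rational 2-chain bounded by $J_j$. Since $\Lambda=-I$, this gives
$$\widetilde\Lambda z=-z\quad\text{for every $\Pi$-invariant }z\in\mathbb Q^{\tilde r}.\tag{1}$$

**Step 2: matching invariant spin$^c$ structures.** Let $\mathcal T\subset\mathcal S(\widetilde Y)$ and $\mathcal T'\subset\mathcal S(\widetilde Y')$ be the sets of elements fixed by $\Pi$. They contain the pullbacks of torsion structures, so they are nonempty. Also $\tilde f_*\mathcal T=\mathcal T'$.

By (R), each $\mathfrak t\in\mathcal T$ has a unique extension $\mathfrak s$ with
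$$\kappa(\mathfrak s)\in(-\tfrac12,\tfrac12]^{\tilde r}.$$
This cube is $\Pi$-invariant, so uniqueness implies that $\mathfrak s$ and $\kappa(\mathfrak s)$ are fixed by $\Pi$. Let $\mathcal E$ be the set of these extensions. Restriction maps $\mathcal E$ into $\mathcal T'$.

Suppose $\mathfrak s_1,\mathfrak s_2\in\mathcal E$ agree on $\widetilde Y'$. By (R′), $\kappa(\mathfrak s_1)-\kappa(\mathfrak s_2)=\widetilde\Lambda z$ for an integer vector $z$. This $z$ is invariant because $\widetilde\Lambda$ is invertible and equivariant. By (1), the difference is the integer vector $-z$. Both points lie in the half-open cube, so $z=0$, and (R′) gives $\mathfrak s_1=\mathfrak s_2$.

Thus $\mathcal E\to\mathcal T'$ is injective. It is bijective because $|\mathcal E|=|\mathcal T|=|\mathcal T'|$. Lemma 2.1 now gives $\sum_{\mathcal E}\delta\le0$. On the other hand, (1) gives
$$\delta(\mathfrak s)=\tilde r/4-|\kappa(\mathfrak s)|^2\ge0\qquad(\mathfrak s\in\mathcal E),$$
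where $|\cdot|$ is the Euclidean norm. Therefore
$$\kappa(\mathfrak s)=(\tfrac12,\dots,\tfrac12)\quad\text{for all }\mathfrak s\in\mathcal E.\tag{2}$$

**Step 3: characters.** Let $\xi:P_k\pi\to\mathbb Q/\mathbb Z$ be a homomorphism vanishing on $P_{k+1}\pi$. It is invariant under conjugation by $\pi$, so it defines a $\Pi$-invariant class in $H^1(\widetilde Y;\mathbb Q/\mathbb Z)$. Let $\beta$ be the Bockstein of $\mathbb Z\to\mathbb Q\to\mathbb Q/\mathbb Z$.

Choose $\mathfrak t\in\mathcal T$. Then $\mathfrak t+\beta\xi\in\mathcal T$ as well. By (2), the extensions in $\mathcal E$ of these two structures differ by a class $x\in H(\widetilde W)$ with
$$v(x)=0,\qquad x|_{\widetilde Y}=\beta\xi .$$
The class $x$ is rationally zero, so $x=\beta\eta$ for some $\eta\in H^1(\widetilde W;\mathbb Q/\mathbb Z)$. Then $\xi-\eta|_{\widetilde Y}$ has zero Bockstein. It therefore lifts to $H^1(\widetilde Y;\mathbb Q)$ and vanishes on torsion homology classes.

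Each lift of $J_i$ is torsion in $H_1(\widetilde Y)$, because $\widetilde W$ is definite. Each lift is also killed by $\eta$, because it bounds a disk in $\widetilde W$. Hence $\xi(J_i)=0$.

Characters separate the points of the finite abelian group $P_k\pi/P_{k+1}\pi$. So $J_i\in P_{k+1}\pi$, which completes the induction. ∎

## 4. Proof of Theorem C

Assume the hypotheses of Theorem C. After taking mirror images if necessary, we have $n>0$.

Surgery on $c$ with slope $-1/n$ is the same as $-1$ surgery on $n$ parallel, pairwise unlinked copies of $c$. Let $W_1$ be the trace of the latter surgery. It contains $L\times[0,1]$, running from $L$ to $L_n$.

Since $\operatorname{lk}(c,L)=0$, we can form the $m$-fold cyclic cover $W_m$ of $W_1$ branched along $L\times[0,1]$. It is a trace with $mn$ handles from $\Sigma_m(L)$ to $\Sigma_m(L_n)\cong\Sigma_m(L)$. We will show that it satisfies the hypotheses of Proposition 3.1.

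### 4.1. Definiteness

**Lemma 4.1.** *Every $W_m$ is definite.*

*Proof.* Push a connected Seifert surface for $L$ into $B^4$. Since $L_n$ is equivalent to $L$, we can cap both ends of $(W_1,L\times[0,1])$ with copies of this pair. We get a closed simply connected 4-manifold $X$ with $\sigma(X)=-n$, containing a closed oriented surface $T$.

The surface $T$ has intersection number $\pm\operatorname{lk}(c,L)=0$ with each of the $n$ handle classes, so $[T]=0$. By the signature formula for cyclic branched covers [H], the $m$-fold cover of $X$ branched along $T$ has signature
$$m\sigma(X)-\frac{m^2-1}{3m}[T]^2=-mn.$$
This cover is $Z\cup W_m\cup(-Z)$, where $Z$ is the branched cover of the cap. Novikov additivity gives $\sigma(W_m)=-mn$. ∎

### 4.2. The linking matrix

Let $t$ generate the deck group of $\Sigma_m(L)$. Let $c_j=t^jc_0$, for $j\in\mathbb Z/m$, be the lifts of $c$. Let $\mu_j,\lambda_j$ be the corresponding lifts of its meridian and Seifert longitude, and let $M_m$ be the exterior of $\bigcup c_j$ in $\Sigma_m(L)$.

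By Lemma 4.1, the $c_j$ are rationally null-homologous. Hence the $\mu_j$ are linearly independent in $H_1(M_m;\mathbb Q)$, and
$$\lambda_0=\ell_m(t)\mu_0,\qquad \ell_m(t)=\sum_j\operatorname{lk}(\lambda_0,c_j)\,t^j\in\mathbb Q[t]/(t^m-1).$$
If $h$ divides $m$, projecting $M_m\to M_h$ shows that
$$\ell_m\equiv\ell_h\pmod{t^h-1}.\tag{3}$$

Let $C_m$ be the symmetric circulant matrix $(\operatorname{lk}(\lambda_i,c_j))$, and let $\mathbf 1_n$ be the $n\times n$ matrix of ones. The linking matrix of $W_m$ is
$$\Lambda_m=-I+\mathbf 1_n\otimes C_m .$$
It is negative definite, so
$$1-n\ell_m(\omega)\ \text{ is real and positive whenever }\omega^m=1.\tag{4}$$

**Lemma 4.2.** *There is a nonzero $a\in\mathbb Z[t^{\pm1}]$, independent of $m$, such that $\ell_m(\omega)=0$ whenever $\omega^m=1$ and $a(\omega)\ne0$.*

*Proof.* Put $R=\mathbb Z[t^{\pm1}]$. Take the infinite cyclic cover of the exterior of $L\cup c$ defined by total linking number with $L$, and let $\mathcal M$ be its first homology. Let $\mu,\lambda\in\mathcal M$ be lifts of the meridian and longitude of $c$ to one boundary torus. Put $\mu'=\mu-n\lambda$.

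The quotients $\mathcal M/R\mu$ and $\mathcal M/R\mu'$ are the Alexander modules of $L$ and $L_n$. Both are torsion of order $\Delta_L$, up to units. In particular $a\lambda=b\mu$ for some $a,b\in R$ with $a\neq0$. Hence
$$a\mu'=(a-nb)\mu .$$

The element $\mu$ is not $R$-torsion, since the $\mu_j$ are independent in $H_1(M_m;\mathbb Q)$ for every $m$. As $\mathcal M/R\mu'$ is torsion, $\mu'$ is not torsion either.

Orders of torsion modules are multiplicative in short exact sequences. Computing the order of $\mathcal M/Ra\mu'$ in two ways shows that $a\Delta_L$ and $(a-nb)\Delta_L$ agree up to a unit. So $a-nb=\pm t^ka$ for some $k$.

Projecting $a\lambda=b\mu$ to $M_m$ gives $a(\omega)\ell_m(\omega)=b(\omega)$. If $a(\omega)\ne0$, it follows that $1-n\ell_m(\omega)=\pm\omega^k$. By (4), this number is $1$. ∎

To handle the zeros of $a$ we use correction terms again, together with an elementary estimate. Write $\langle x\rangle$ for the distance from $x$ to the nearest integer.

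**Lemma 4.3.** *If $y\in\mathbb Q^q$ has coordinate sum zero, then some $z\in\mathbb Z^q$ with coordinate sum zero satisfies*
$$|y-z|^2\le\frac q4-\sum_i\langle y_i-\tfrac12\rangle^2 .$$

*Proof.* Let $\phi_i\in[0,1)$ be the fractional part of $y_i$, and reorder so that $\phi_1\ge\dots\ge\phi_q$. The sum $s=\sum\phi_i$ is an integer. Define $z$ by rounding the first $s$ coordinates up and the others down. Its coordinate sum is zero.

The weights $\phi_i$ lie in $[0,1]$ and sum to $s$, so $\sum_i\phi_i^2\le\sum_{i\le s}\phi_i$. Therefore
$$|y-z|^2=\sum_i\phi_i^2+s-2\sum_{i\le s}\phi_i\le\sum_i\phi_i(1-\phi_i)=\frac q4-\sum_i(\phi_i-\tfrac12)^2 .$$
Finally, $|\phi_i-\frac12|=\langle y_i-\frac12\rangle$.  ∎

**Proposition 4.4.** *For every $m$ we have $C_m=0$, and hence $\Lambda_m=-I$.*

*Proof.* Let $h\ge1$ be such that every root of unity that is a zero of $a$ is an $h$-th root of unity. Every positive integer divides some such $h$. By (3), it suffices to prove $C_h=0$.

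Put $r_0=nh$ and $B=\Lambda_h+I$, and suppose that $B\ne0$. We derive a contradiction from $W_m$ with $m=qh$, where $q$ is large and suitably divisible. Write $r=qr_0$ and $\Lambda=\Lambda_m$.

**Step 1: the form of $\Lambda$.** By Lemma 4.2, $\ell_m$ vanishes at all $m$-th roots of unity with $\omega^h\ne1$. Its coefficients are therefore $h$-periodic. By (3), they are the coefficients of $\ell_h$ divided by $q$.

Group the coordinates of $\mathbb Q^r$ into $r_0$ blocks of size $q$, each consisting of the lifts of one handle of $W_h$. Let $\varepsilon:\mathbb Q^r\to\mathbb Q^{r_0}$ sum over each block. Let $\iota:\mathbb Q^{r_0}\to\mathbb Q^r$ repeat each coordinate throughout its block. We have shown that
$$\Lambda=-I+\tfrac1q\,\iota B\varepsilon .\tag{5}$$
Consequently $\Lambda=-I$ on $\ker\varepsilon$, while $\Lambda\iota=\iota\Lambda_h$ and $\varepsilon\Lambda=\Lambda_h\varepsilon$.

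For $x\in\mathbb Q^r$, let $x^\circ=x-\frac1q\iota\varepsilon x$ be its orthogonal projection to $\ker\varepsilon$. Then
$$x^T\Lambda^{-1}x=-|x^\circ|^2+\tfrac1q(\varepsilon x)^T\Lambda_h^{-1}(\varepsilon x).\tag{6}$$

**Step 2: a common transversal.** Both $\mathbb Z^r$ and $\Lambda\mathbb Z^r$ meet $\ker\varepsilon$ in the lattice $A=\mathbb Z^r\cap\ker\varepsilon$. Their images under $\varepsilon$ are $\mathbb Z^{r_0}$ and $\Lambda_h\mathbb Z^{r_0}$.

By Lemma 2.2, fix a bounded common transversal $F_0$ for $W_h$. It does not depend on $q$. Let $F_1\subset\ker\varepsilon$ consist of one shortest vector from each coset of $A$. Put
$$F=\{x\in\mathbb Q^r:\ \varepsilon x\in F_0,\ x^\circ\in F_1\}.$$
In any coset of $\mathbb Z^r$ or of $\Lambda\mathbb Z^r$, the vectors with $\varepsilon x\in F_0$ form a single coset of $A$. Exactly one of these has $x^\circ\in F_1$. So $F$ is a common transversal for $W_m$.

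By (R) and (R′), the set $\mathcal E=\kappa^{-1}(F)$ restricts bijectively onto the torsion spin$^c$ structures at each end. Lemma 2.1 gives
$$\sum_{\mathfrak s\in\mathcal E}\delta(\mathfrak s)\le0.\tag{7}$$
Applying Lemma 4.3 in each block and using (6), we also have
$$\delta(\mathfrak s)\ge\sum_{i=1}^r\big\langle\kappa(\mathfrak s)^\circ_i-\tfrac12\big\rangle^2-\frac Cq\qquad(\mathfrak s\in\mathcal E).\tag{8}$$
Here $C=\sup_{w\in F_0}|w^T\Lambda_h^{-1}w|$ is finite and independent of $q$.

**Step 3: the sum is positive.** Since $B\neq0$, we can fix $w\in\mathbb Z^{r_0}$ and an integer $k\geq1$ such that $y=Bw/k$ is not an integer vector. Take $q$ divisible by $k$ and such that $qy$ is an integer vector.

Choose $z,z'\in\mathbb Z^r$ with $\varepsilon z=(q/k)w$ and $\varepsilon z'=qy$. By (5),
$$u:=\Lambda z+z-z'=\iota y-z' .$$
Thus $u\in\ker\varepsilon$ and $u\equiv\iota y\pmod{\mathbb Z^r}$. Since $u\in\Lambda\mathbb Z^r+\mathbb Z^r$, we have $u=v(x)$ for some $x\in H(W_m)$.

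For $\mathfrak s\in\mathcal E$, let $\mathfrak s^*\in\mathcal E$ be the element that agrees with $\mathfrak s+x$ on $\Sigma_m(L)$. The map $\mathfrak s\mapsto\mathfrak s^*$ is a permutation of $\mathcal E$.

The vectors $\kappa(\mathfrak s^*)$ and $\kappa(\mathfrak s)+u$ are congruent modulo $\mathbb Z^r$, and $\varepsilon$ maps both into $F_0$. They therefore differ by an element of $A$. Hence
$$\kappa(\mathfrak s^*)^\circ\equiv\kappa(\mathfrak s)^\circ+\iota y\pmod{\mathbb Z^r}.$$
The triangle inequality gives $\langle\alpha\rangle^2+\langle\alpha+\theta\rangle^2\ge\frac12\langle\theta\rangle^2$ for all real $\alpha,\theta$. So (8) yields
$$\delta(\mathfrak s)+\delta(\mathfrak s^*)\ge\frac q2\sum_{j=1}^{r_0}\langle y_j\rangle^2-\frac{2C}{q}.$$
The right side is positive for large $q$. Summing over $\mathcal E$ contradicts (7). ∎

### 4.3. Conclusion of the proof

By Lemma 4.1 and Proposition 4.4, Proposition 3.1 applies to every $W_m$. This proves part 1 of Theorem C.

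For part 2, let $m$ be the order of the target of $\varphi$, and let $G_m$ be the kernel of $G\to\mathbb Z/m$. The group $\pi_1\Sigma_m(L)$ is the quotient of $G_m$ by the $m$-th powers of all meridians, and $\varphi$ kills these. Moreover, $G_m$ is generated by $G_0$ and one such power, so $\varphi(G_m)=\varphi(G_0)$.

Thus $\varphi|_{G_m}$ factors through a nilpotent quotient of $\pi_1\Sigma_m(L)$. Part 1 gives $\varphi(c)=1$. ∎

## 5. Proof of Theorem A

We use two published results.

**Theorem (Gainullin [Gai]).** *Let $J$ be a null-homologous knot in an L-space $Y$. If $Y_{1/q}(J)\cong Y$ for some integer $q\neq0$, then $J$ bounds an embedded disk.*

**Equivariant Dehn lemma (Meeks–Yau [MY]).** *Let a finite group act smoothly on a compact oriented 3-manifold $M$, preserving orientation. Let $\mathcal C\subset\partial M$ be an invariant union of disjoint simple closed curves, each null-homotopic in $M$, on which the group acts freely. Then $\mathcal C$ bounds an invariant union of disjoint embedded disks.*

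Let $c=\partial D$ be cosmetic, and suppose $Y=\Sigma_2(L)$ is an L-space. Then $|\Delta_L(-1)|=|H_1(Y)|\ne0$, so §4 applies. The two lifts $c_0,c_1$ of $c$ are null-homologous by Theorem C, and $\operatorname{lk}(c_0,c_1)=0$ by Proposition 4.4.

Thicken $D$ to a ball $D\times[-1,1]$ meeting $L$ in two vertical arcs. The preimage of $D$ in $Y$ is an annulus with boundary $c_0\cup c_1$. Let $J$ be its core. The preimage of the ball is a solid torus neighbourhood of $J$. Let $M$ be the exterior of this solid torus.

The knot $J$ is isotopic to $c_1$ in the complement of $c_0$. So $J$ is null-homologous, and the parallel curves $c_0,c_1\subset\partial M$ are Seifert longitudes of $J$.

Each half twist of the two arcs lifts to a Dehn twist of the annulus. This is the Montesinos trick, and it shows that $\Sigma_2(L_n)$ is obtained by surgery on $J$ with slope $\pm1/(2n)$. Since $\Sigma_2(L_n)\cong Y$, Gainullin's theorem shows that $J$ bounds a disk. Hence $c_0$ and $c_1$ are null-homotopic in $M$.

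The covering involution exchanges $c_0$ and $c_1$. By the equivariant Dehn lemma, they bound disjoint disks in $M$ that are exchanged by the involution. Either disk therefore misses the fixed set and projects injectively to $S^3\setminus L$. Its image is an embedded disk with boundary $c$, so $c$ is nugatory. ∎

## 6. Proof of Theorem B

We again use two published results. The first is the standard consequence of Gabai's Dehn filling theorem [Gab, Corollary 2.4]; see [ST] and [KL, §2].

**Theorem (Gabai).** *Let $c$ be a crossing circle of a knot $K$, with $K\cup c$ non-split, and let $n\neq0$. Then $K$ has a Seifert surface disjoint from $c$ of genus $\max\{g(K),g(K_n)\}$.*

**Theorem (Stallings [St]).** *Let $p$ be prime, and define $P_k$ using $N=p$. Suppose a homomorphism $\Gamma_1\to\Gamma_2$ is bijective on $H_1(-;\mathbb F_p)$ and surjective on $H_2(-;\mathbb F_p)$. Then it induces isomorphisms $\Gamma_1/P_k\Gamma_1\to\Gamma_2/P_k\Gamma_2$ for all $k$.*

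Let $c=\partial D$ be a cosmetic crossing circle of a knot $K$ with $\deg\Delta_K=2g(K)$. If $K\cup c$ is split, then $c$ is nugatory. Otherwise, Gabai's theorem gives a minimal genus Seifert surface $S$ disjoint from $c$.

In general position, $S\cap D$ consists of one arc $\gamma$ and some circles. Shrink $D$ to a small neighbourhood of $\gamma$. This changes $c$ only by an isotopy in $S^3\setminus K$. Let $X$ be the exterior of a regular neighbourhood $S\times[-1,1]$ of $S$. Then $c$ is isotopic to the simple closed curve $\partial(\gamma\times[-1,1])$ on $\partial X$, and we identify it with that curve.

Let $V$ be a Seifert matrix for $S$. The degree hypothesis says that $\det V\ne0$.

**Claim.** *If $p$ is a prime not dividing $\det V$, and $N=p$, then $c\in P_k\pi_1X$ for every $k$.*

*Proof.* The two push-offs $S\to X$ are represented on first homology by $V$ and $V^T$. Also $H_2(X;\mathbb F_p)=0$, by Alexander duality. So both push-offs are $\mathbb F_p$-homology equivalences.

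The infinite cyclic cover $E_\infty$ of the knot exterior is a chain of copies of $X$ glued along copies of $S$. By excision and passage to the direct limit, $X\to E_\infty$ is an $\mathbb F_p$-homology equivalence.

We have $\pi_1E_\infty=G_0$, and $H_2(G_0;\mathbb F_p)$ is a quotient of $H_2(E_\infty;\mathbb F_p)=0$. Stallings' theorem therefore gives an isomorphism
$$\pi_1X/P_k\pi_1X\ \xrightarrow{\ \cong\ }\ \Pi:=G_0/P_kG_0 .$$
In particular, $\Pi$ is a finite $p$-group, and $G/P_kG_0\cong\Pi\rtimes\mathbb Z$.

Some subgroup $m\mathbb Z$, with $m>0$, acts trivially on $\Pi$. We obtain a finite quotient $\Pi\rtimes\mathbb Z/m$ of $G$ in which $G_0$ has nilpotent image $\Pi$. By Theorem C, $c$ is trivial in $\Pi$. The displayed isomorphism proves the claim. ∎

**The handlebody case.** If $X$ is a handlebody, then $\pi_1X$ is free and hence residually a finite $p$-group. The claim shows that $c$ is null-homotopic in $X$. By Dehn's lemma it bounds an embedded disk in $X$, so it is nugatory.

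**The genus one case.** The claim with $k=2$ shows that $[c]$ is divisible by infinitely many primes in the free abelian group $H_1(X)$. So $[c]=0$. For every closed curve $\alpha\subset S$ we then have
$$\alpha\cdot\gamma=\pm\operatorname{lk}(\alpha,c)=0,$$
and hence $\gamma$ separates $S$. A separating arc in a once-punctured torus cuts off a disk. The double of that disk in $\partial X$ has boundary $c$, so $c$ is nugatory.

**The listed classes.** Suppose the exterior $X$ of a minimal genus Seifert surface is not a handlebody. Since $X$ is irreducible, maximal compression of $\partial X$ leaves a closed incompressible surface of positive genus. This surface is also incompressible in $S^3\setminus K$, because $\pi_1X$ injects into $G$. It misses the Seifert surface, so every loop on it has linking number zero with $K$.

No such surface exists in any of the listed classes.

- For a positive knot, Ozawa [Oz] proved that every closed incompressible surface in the complement carries a loop having nonzero linking number with the knot.
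- For a Montesinos knot, every closed incompressible surface in the complement carries a loop isotopic to a meridian, by Oertel's classification [Oe].
- For a small knot, every such surface is boundary-parallel by definition, so it also carries a meridian.

Finally, positive knots are homogeneous, so they satisfy $\deg\Delta_K=2g(K)$ by Cromwell [C]. This completes the proof of Theorem B. ∎
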